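\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{conjecture}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

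\title{\bfseries Balls in metabelian groups: geometry, structure and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The large-scale geometry of a nilpotent group is conjectured to determine its real Mal'cev completion. We prove this for a class of metabelian groups of arbitrary nilpotency class and with arbitrarily many generators. The class contains every nilpotent group $\Z^n\rtimes\Z^k$ satisfying a non-degeneracy condition on its quotient of class $3$. No assumption is made on the second group, so any finitely generated group quasi-isometric to one of these is virtually a lattice in the same Lie group. The class contains families of arbitrarily large dimension sharing a single asymptotic cone, and we obtain their complete classification up to quasi-isometry. The proof rescales a quasi-isometry according to its own failure to preserve a family of cosets. The resulting limit is Lipschitz in the Euclidean sense, and so can be analysed by ordinary differentiation.
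\end{abstract}

\tableofcontents

\section{Introduction}
By theorems of Gromov \cite{gromov} and Mal'cev \cite{malcev}, a finitely generated group whose balls have polynomial volume is virtually a lattice in a simply connected nilpotent Lie group. Losert \cite{losert} showed that, modulo a finite normal subgroup, the whole group is a lattice in a canonical finite extension of that Lie group. Tessera and Tointon \cite{tt} call this extension the \emph{Mal'cev--Losert completion}. They construct local versions of it from a single ball of polynomial volume, and bound their dimension and index sharply in terms of that volume.

Volume therefore controls the size of the completion. One would like to know whether the geometry of the balls determines the completion itself. This is the quasi-isometric classification problem for nilpotent groups; see \cite[Conjecture 19.114]{cornulier} and \cite{fm,lpt}.

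\begin{conjecture}\label{conj}
Quasi-isometric simply connected nilpotent Lie groups are isomorphic.
\end{conjecture}

In this paper we prove Conjecture \ref{conj} whenever one of the two groups belongs to a certain class of metabelian groups. We do not prove it in general.

\subsection{A brief history of the classification problem}
Pansu \cite{pansu83,pansu89} proved that quasi-isometric nilpotent groups have isomorphic \emph{associated graded} Lie algebras. This is exactly the information carried by the asymptotic cone, and it proves Conjecture \ref{conj} for groups of class at most $2$. Shalom \cite{shalom} was the first to separate two groups with the same cone, by showing that Betti numbers are quasi-isometry invariants. Sauer \cite{sauer} extended this to the real cohomology algebra, and Gotfredsen and Kyed \cite{gk} removed the need for the Lie groups to have lattices.

Amann \cite{amann} found families of Lie algebras that are determined by their associated graded and cohomology algebras, and which therefore satisfy the conjecture. Llosa Isenrich, Pallier and Tessera \cite{lpt} separated groups with the same cone by their Dehn functions. Kleiner, M\"uller and Xie \cite{kmx} proved that suitable products can be quasi-isometric only if their factors are. See also \cite{mst} for recent work involving cohomology.

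A recent preprint \cite{das} announces Conjecture \ref{conj} as a consequence of the same statement for integrable measure equivalence. That stronger statement conflicts with a theorem of Delabie, Llosa Isenrich and Tessera \cite{dlt}, according to which integrable measure equivalence remembers only the associated graded algebra. We make no use of \cite{das}.

\subsection{Outline of new results}
We write $\gamma_j\g$ for the lower central series of a Lie algebra $\g$.

\begin{definition*}[affine type]
Let $G$ be a simply connected nilpotent Lie group with Lie algebra $\g$, and let $\fc$ be the centraliser of $[\g,\g]$ in $\g$. We say that $G$ is of \emph{affine type} if
\begin{enumerate}[label=(\roman*)]
\item $\fc$ is abelian; and
\item $[X,[\g,\fc]]\not\subseteq\gamma_4\g$ for every $X\in\g\setminus\fc$.
\end{enumerate}
\end{definition*}

The motivating examples are the groups of affine maps $\R^n\rtimes\exp\U$, where $\U$ is a vector space of commuting nilpotent matrices such that
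\begin{equation}\label{eq:nondeg}
X\U\R^n\not\subseteq\U^3\R^n\qquad\text{for every non-zero }X\in\U.
\end{equation}
In this case $\fc=\R^n$. Condition \eqref{eq:nondeg} depends only on the action of $\U$ on $\R^n/\U^3\R^n$, and places no restriction on the rest of the module.

\begin{theorem}[quasi-isometric rigidity]\label{thm:main}
Let $G$ and $G'$ be quasi-isometric simply connected nilpotent Lie groups, and suppose that $G$ is of affine type. Then $G$ and $G'$ are isomorphic.
\end{theorem}

The isomorphism is constructed from the quasi-isometry, so no classification of Lie algebras or computation of invariants is involved. Note that neither group is assumed to be isomorphic to its cone, and that $G'$ is not assumed to be metabelian.

\begin{remark*}
Not every metabelian group is of affine type. For example, the Heisenberg group fails (i), and free metabelian nilpotent groups of class at least $3$ fail (ii).
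\end{remark*}

\subsection{First corollaries}
The following corollaries are proved in Section \ref{sec:apps}. In the first two, $\Gamma$ is a lattice in a group $G$ of affine type, equipped with a word metric.

\begin{corollary}\label{cor:groups}
A finitely generated group is quasi-isometric to $\Gamma$ if and only if it has polynomial growth and the identity component of its Mal'cev--Losert completion is isomorphic to $G$.
\end{corollary}

In fact one large ball is enough. As in \cite{tt}, given a group $H$ with generating set $S$, we write $R_{H,S}(r)$ for the set of its relations of length at most $r$.

\begin{corollary}[a single ball determines the local completion]\label{cor:ball}
For all $L,m\in\N$ there exists $n_0=n_0(\Gamma,L,m)$ such that the following holds. Let $H$ be a group with a symmetric generating set $S$ of size at most $m$ containing the identity. Suppose that for some $n\ge n_0$ there is an $(L,L)$-quasi-isometric embedding $S^n\to\Gamma$ taking $1$ to $1$, whose image is $L$-dense in the ball of radius $n/L$. Then for some $r\le n$ the group $\langle S\mid R_{H,S}(r)\rangle$ has polynomial growth, and the identity component of its Mal'cev--Losert completion is isomorphic to $G$.
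\end{corollary}

For semidirect products, the classification reduces to linear algebra.

\begin{corollary}\label{cor:matrices}
Let $\Z^n\rtimes\Z^k$ be defined by commuting unipotent matrices whose logarithms form a basis of a space $\U$ satisfying \eqref{eq:nondeg}. Two such groups are quasi-isometric if and only if they have the same value of $n$ and their spaces $\U$ are conjugate under $\GL_n(\R)$.
\end{corollary}

To see how much this adds to Pansu's theorem, let $\m$ be the ideal of $\R[x_1,\ldots,x_k]$ generated by the variables. Given an ideal $I\subseteq\m^3$ containing a power of $\m$, let $G_I$ be the group with Lie algebra $(\R[x_1,\ldots,x_k]/I)\rtimes\R^k$, where $\R^k$ acts by multiplication by linear forms.

\begin{corollary}\label{cor:ideals}
The groups $G_I$ and $G_J$ are quasi-isometric if and only if $I$ and $J$ differ by a linear change of variables. In particular, for every $d\in\N$ there is a family of groups parametrised by $\R^d$, all with the same associated graded Lie algebra, in which each quasi-isometry class is a semialgebraic set of dimension at most $4$.
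\end{corollary}

\section{Precise statement of results}\label{sec:statements}
Theorem \ref{thm:main} follows from three propositions, which we state here. Until Section \ref{sec:apps} we fix a group $G$ of affine type, a simply connected nilpotent Lie group $G'$, left-invariant Riemannian metrics on both, and a quasi-isometry $f:G\to G'$.

Choose subspaces $V_j$ such that $\gamma_j\g=V_j\oplus\gamma_{j+1}\g$, and use them to identify $\g$ as a vector space with the associated graded algebra $\gr\g$. Do the same for $\g'$. Since $[\gamma_2\g,\gamma_2\g]\subseteq\gamma_4\g$, condition (ii) implies that $\gamma_2\g\subseteq\fc$. We may therefore write
\[
\fc=K\oplus\gamma_2\g,\qquad V_1=B\oplus K.
\]
Conditions (i) and (ii) imply that in $\gr\g$ we have
\begin{equation}\label{eq:graded}
K=\{Y\in V_1:[Y,V_2]=0\},\qquad[K,K]=0,\qquad[b,[B,K]]\ne0\ \text{ for all }b\in B\setminus\{0\}.
\end{equation}
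Define $K'\subseteq V_1'$ by the first of these formulas in $\gr\g'$, and choose a complement $B'$. By Pansu's theorem there is a graded isomorphism $\gr\g\to\gr\g'$. Every such isomorphism takes $K$ to $K'$, so all of \eqref{eq:graded} holds in $\gr\g'$.

Let $\beta:G\to B$ and $\beta':G'\to B'$ be the homomorphisms given by the $B$- and $B'$-components of the logarithm. Set $u=\beta'\circ f$, and define
\[
\Lambda(\ell)=\sup\{|u(x\exp Y)-u(x)|:x\in G,\ Y\in K,\ |Y|\le\ell\}.
\]
The function $\Lambda$ is non-decreasing and subadditive. It would vanish if $f$ were an isomorphism.

\begin{prop}[cosets are almost preserved]\label{prop:cosets}
We have $\Lambda(\ell)=o(\ell^\delta)$ for every $\delta>0$.
\end{prop}

\begin{prop}[the quotient map is almost affine]\label{prop:affine}
There exist points $x_n\in G$, radii $r_n\to\infty$, and linear isomorphisms $\theta_n:B\to B'$ with $\|\theta_n^{\pm1}\|$ bounded, such that
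\[
|u(x_ng)-u(x_n)-\theta_n\beta(g)|\le r_n^{o(1)}\qquad\text{whenever }d(1,g)\le r_n.
\]
\end{prop}

\begin{prop}[averaging]\label{prop:average}
Let $\phi:G'\to G$ be a quasi-isometry. Suppose there exist points $y_n\in G'$, radii $R_n\to\infty$, and a bounded sequence of homomorphisms $\chi_n:G'\to B$ such that
\[
|\beta\phi(y_ng)-\beta\phi(y_n)-\chi_n(g)|\le R_n^{o(1)}\qquad\text{whenever }d(1,g)\le R_n.
\]
Then $G'$ is isomorphic to $G$.
\end{prop}

The main step is Proposition \ref{prop:cosets}. Pansu's theorem gives only $\Lambda(\ell)=o(\ell)$, since the asymptotic cone cannot see sublinear errors. To go further we rescale $B$ by $\Lambda(\ell)$ and the $j$th layer of $\fc$ by $\ell\Lambda(\ell)^{j-1}$. This keeps the error of unit size. Because $\Lambda(\ell)=o(\ell)$, it also makes the limit of $f$ Lipschitz along $\fc$ in the Euclidean sense. The symmetry of second derivatives then forces the error to vanish.

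Several ingredients have precedents. Invariant foliations and the divergence of their leaves are used by Xie \cite{xie} and Le Donne and Xie \cite{ldx} to study maps of Carnot groups, and by Farb and Mosher \cite{fm} for abelian-by-cyclic groups. Averaging over F\o lner sets to obtain algebraic information from a quasi-isometry goes back to Shalom \cite{shalom}. Smoothing by a centre of mass is due to Buser and Karcher \cite{bk}; see also \cite{kmx}.

\section{Background and notation}
We write $X\ll Y$ or $X=O(Y)$ to mean that $|X|\le CY$, where $C$ may depend on $G$, $G'$, $f$ and the choices made above. Further dependence is indicated by subscripts. We write $|g|=d(1,g)$, and $X_j$ for the component of degree $j$ of an element $X$ of a graded vector space. A theorem of Guivarc'h \cite{guiv} states that
\begin{equation}\label{eq:guiv}
1+|\exp X|\asymp1+\sum_j|X_j|^{1/j}.
\end{equation}

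\subsection{Blow-downs}
Let $\delta_r$ be the linear map multiplying $V_j$ by $r^j$. We view it also as a map of the group via the exponential. Write $G_\infty$ for the Carnot group with Lie algebra $\gr\g$, equipped with a Carnot--Carath\'eodory metric.

\begin{theorem}[Pansu \cite{pansu83,pansu89}; see also \cite{breuillard}]\label{thm:pansu}
Let $\phi:H\to H'$ be a quasi-isometry of simply connected nilpotent Lie groups, let $x_n\in H$, and let $r_n\to\infty$. Then a subsequence of the maps
\[
x\mapsto\delta_{1/r_n}\bigl(\phi(x_n)^{-1}\phi(x_n\delta_{r_n}x)\bigr)
\]
converges locally uniformly, in exponential coordinates, to a bi-Lipschitz homeomorphism $h:H_\infty\to H'_\infty$. The bi-Lipschitz constant depends only on $\phi$ and the metrics. Moreover, for almost every $x\in H_\infty$ the maps $\delta_{1/t}(h(x)^{-1}h(x\delta_t\,\cdot))$ converge locally uniformly as $t\to0$ to a graded isomorphism.
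\end{theorem}

We call $h$ the \emph{blow-down} of $\phi$ along $(x_n,r_n)$, and the graded isomorphism the \emph{differential} of $h$ at $x$.

\begin{lemma}\label{lem:good}
Let $\phi$ be as in Theorem \ref{thm:pansu}, let $y_n\in H$, and let $R_n\to\infty$. After passing to a subsequence, there exist $x_n$ and $r_n$ with $d(x_n,y_n)\le R_n/2$ and $R_n^{1/2}\le r_n=o(R_n)$ such that the blow-down of $\phi$ along $(x_n,r_n)$ is a graded isomorphism.
\end{lemma}
\begin{proof}
Take a blow-down along $(y_n,R_n)$, and a point $x$ close to the identity at which it has a differential. Set $x_n=y_n\delta_{R_n}x$ and $r_n=t_nR_n$, where $t_n\to0$ sufficiently slowly.
\end{proof}

\subsection{Approximate zeros of polynomials}
We use the following global form of the \L ojasiewicz inequality.

\begin{theorem}[H\"ormander \cite{hormander}]\label{thm:loj}
Let $\Omega$ be a polynomial map between finite-dimensional real vector spaces, with non-empty zero set $Z$. Then there exist $C,M,N>0$ such that $d(\alpha,Z)^N\le C(1+|\alpha|)^M|\Omega(\alpha)|$ for all $\alpha$.
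\end{theorem}

\section{Cosets of the centraliser}\label{sec:cosets}
In this section we prove Proposition \ref{prop:cosets}. We start with what can be read off from the cone.

\begin{lemma}\label{lem:sublinear}
We have $\Lambda(\ell)=o(\ell)$. Moreover, if $x\in G$ and $Y\in K$ with $|Y|$ large enough, then the $K'$-component of $\log(f(x)^{-1}f(x\exp Y))$ has norm $\gg|Y|$, uniformly in $x$.
\end{lemma}
\begin{proof}
Let $h$ be a blow-down of $f$ and let $Y\in K$. For each $x$ the curve $t\mapsto h(x\exp tY)$ is Lipschitz, and hence horizontal. The differentials of $h$ take $K$ to $K'$, so by Fubini's theorem, for almost every $x$ this curve has left-trivialised velocity in $K'$ almost everywhere. Since $K'$ is a subalgebra of $\gr\g'$, the curve stays in a coset of $\exp K'$. By continuity this holds for every $x$.

Thus $h(\exp Y)\in\exp K'$, and $|\log h(\exp Y)|\gg|Y|$ because $h$ is bi-Lipschitz. If either assertion of the lemma failed along a sequence $(x_n,Y_n)$, then a blow-down along $(x_n,|Y_n|)$ would contradict this.
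\end{proof}

\subsection{Coordinates in the domain}
Since $\fc$ is abelian and contains $\gamma_2\g$, the operators $\ad b$ with $b\in B$ commute on $\fc$, and $\mathrm{Ad}(g)$ restricts to $e^{\ad\beta(g)}$ on $\fc$. This module need not be graded, so we parametrise by one that is.

Fix an integer $s\ge3$ at least as large as the class of $G$, and set
\[
F=F_1\oplus\cdots\oplus F_s,\qquad F_j=\mathrm{Sym}^{j-1}(B)\otimes K.
\]
Let $B$ act on $F$ by multiplication, with $BF_s=0$. Let $\iota:F\to\fc$ be the $B$-equivariant linear map extending the inclusion of $F_1=K$, and abbreviate $E(k)=\exp\iota(k)$. Then $E:F\to G$ is a homomorphism, and
\begin{equation}\label{eq:E}
E(e^{\beta(g)}k)\,g=g\,E(k),\qquad|E(k)|\ll1+\sum_j|k_j|^{1/j}.
\end{equation}

\begin{lemma}\label{lem:generation}
There exist $b_1,\ldots,b_N\in B$ such that, for every $\sigma>0$, every $k\in F$ can be written as
\begin{equation}\label{eq:generation}
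k=\sum_{i=1}^Ne^{\sigma b_i}Y_i,\qquad\text{with }Y_i\in K\text{ and }|Y_i|\ll\sum_j\sigma^{1-j}|k_j|.
\end{equation}
Consequently, for every $x\in G$ we have
\begin{equation}\label{eq:leak}
|u(xE(k))-u(x)|\ll1+\sigma+\Lambda\Bigl(\sum_j\sigma^{1-j}|k_j|\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
The vectors $e^bY$ with $b\in B$ and $Y\in K$ span $F$, which gives \eqref{eq:generation} for $\sigma=1$. The general case follows on conjugating by the linear map that multiplies $F_j$ by $\sigma^{j-1}$. By \eqref{eq:E} we then have
\[
E(k)=\prod_i\exp(\sigma b_i)\exp(Y_i)\exp(-\sigma b_i).
\]
Summing the increments of $u$ over these $3N$ factors gives \eqref{eq:leak}.
\end{proof}

\subsection{Coordinates in the target}
We need only the quotient $\bar G=G'/\gamma_4G'$. Its Lie algebra is $B'\oplus\fa$, where $\fa$ is the ideal
\[
\fa=A_1\oplus A_2\oplus A_3,\qquad A_1=K',\quad A_2=V_2',\quad A_3=V_3'.
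\]
We do not yet know that $\fa$ is abelian. However, \eqref{eq:graded} shows that its bracket has the form $[a,a']=\omega(a_1,a_1')$ for some alternating map $\omega:A_1\times A_1\to A_3$.

Given $v\in B'$ and $a\in\fa$, we write $va$ for their bracket in the graded algebra. Thus $vA_i\subseteq A_{i+1}$, and $\ad v$ differs on $\fa$ from multiplication by $v$ only by a map $A_1\to A_3$. By \eqref{eq:graded},
\begin{equation}\label{eq:faithful}
\text{no non-zero element of $B'$ annihilates $B'A_1$, and hence none annihilates $A_1$.}
\end{equation}

The image in $\bar G$ of an element $g\in G'$ can be written uniquely as $\exp P(g)\exp\beta'(g)$ with $P(g)\in\fa$. The component $P_1$ is a homomorphism, and \eqref{eq:guiv} gives $|P_i(g)|\ll(1+|g|)^i$. We also have
\begin{equation}\label{eq:product}
\exp P(gh)=\exp P(g)\cdot\exp\bigl(e^{\ad\beta'(g)}P(h)\bigr)\cdot c,
\end{equation}
where $c=\exp\beta'(g)\exp\beta'(h)\exp(-\beta'(gh))$ lies in $\exp\fa$ and satisfies $|c|\ll|\beta'(g)|+|\beta'(h)|$.

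The next lemma says that a path that stays near a coset of $\ker\beta'$ can only move through $\fa$ at linear speed, up to a term involving $\omega$.

\begin{lemma}\label{lem:chain}
Let $R\ge1$. Suppose that $1=g_0,g_1,\ldots,g_N\in G'$ satisfy $d(g_{m-1},g_m)\le R$ and $|\beta'(g_m)|\le R$ for each $m$. Then
\[
|P_1(g_N)|\ll NR,\qquad|P_2(g_N)|\ll NR^2,\qquad|P_3(g_N)|\ll NR^3+\|\omega\|N^2R^2.
\]
\end{lemma}
\begin{proof}
In $\bar G$ we have
\[
\exp(-P(g_{m-1}))\exp P(g_m)=\exp\beta'(g_{m-1})\cdot g_{m-1}^{-1}g_m\cdot\exp(-\beta'(g_m)).
\]
This element of $\exp\fa$ has length $O(R)$, so its $A_i$-component is $O(R^i)$. The lemma follows on multiplying these $N$ elements together in $\exp\fa$.
\end{proof}

\subsection{The rescaled limit}
The following proposition is the heart of the paper.

\begin{prop}\label{prop:limit}
Let $\eta>0$ and set $\kappa(\tau)=\tau^\eta+\tau$. Suppose that $\ell_n,\Theta_n\to\infty$ are such that
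\begin{enumerate}[label=(\roman*)]
\item $\Theta_n=o(\ell_n)$;
\item the sequence $\ell_n\Theta_n^{-2}\omega$ is bounded; and
\item $\Lambda(\tau\ell_n)\ll1+\Theta_n\kappa(\tau)$ for all $\tau>0$.
\end{enumerate}
Then $\Lambda(\ell_n)=o(\Theta_n)$ and $\ell_n\Theta_n^{-2}\omega\to0$.
\end{prop}

The hypotheses pass to subsequences, so it suffices to prove the conclusions along a subsequence. We may therefore assume that $\ell_n\Theta_n^{-2}\omega$ converges to some $\omega_\infty$. Choose $x_n\in G$ and $Y_n\in K$ with $|Y_n|\le1$ such that
\begin{equation}\label{eq:extremal}
|u(x_n\exp\ell_nY_n)-u(x_n)|\ge\tfrac12\Lambda(\ell_n).
\end{equation}
Let $\Delta_n$ denote multiplication by $\ell_n\Theta_n^{j-1}$ on both $F_j$ and $A_j$. For $Q\in F$ and $X\in\g$, set
\[
p_n(Q,X)=x_nE(\Delta_nQ)\exp(\delta_{\Theta_n}X),
\]
and define
\[
u^n(Q,X)=\Theta_n^{-1}\bigl(u(p_n(Q,X))-u(x_n)\bigr),\qquad P^n(Q,X)=\Delta_n^{-1}P\bigl(f(x_n)^{-1}f(p_n(Q,X))\bigr).
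\]
Throughout this subsection $b$ denotes the $B$-component of $X$. Since $\Delta_ne^b=e^{\Theta_nb}\Delta_n$, it follows from \eqref{eq:E} that
\begin{equation}\label{eq:translate}
p_n(Q+e^bk,X)=p_n(Q,X)E(\Delta_nk).
\end{equation}

\begin{lemma}\label{lem:limit}
After passing to a subsequence, $u^n$ converges locally uniformly to a continuous map $U:F\times\g\to B'$, and $P^n$ converges locally uniformly to a locally Lipschitz map $\Phi:F\to\fa$ that does not depend on $X$. These maps have the following properties.
\begin{enumerate}[label=(\alph*)]
\item For each $Q$ the map $U(Q,\cdot)$ is surjective.
\item For all $Q,k\in F$, $X\in\g$ and $\sigma>0$ we have
\[
|U(Q+e^bk,X)-U(Q,X)|\ll\sigma+\kappa\Bigl(\sum_j\sigma^{1-j}|k_j|\Bigr).
\]
\item For all $Q\in F$ and $Y\in F_1$ we have $|\Phi_1(Q+Y)-\Phi_1(Q)|\gg|Y|$.
\item Suppose $\Phi$ is differentiable at $Q$, and let $T_Q$ be the value at $Q$ of $d\Phi-\frac12\omega_\infty(\Phi_1,d\Phi_1)$. Then for every $X\in\g$ the linear map $e^{-U(Q,X)}T_Qe^b$ takes each $F_j$ into $A_j$, where $A_j=0$ for $j>3$.
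\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:translate}, hypothesis (iii), and \eqref{eq:leak} with $\sigma\Theta_n$ in place of $\sigma$, we have
\begin{equation}\label{eq:equi}
|u^n(Q+e^bk,X)-u^n(Q,X)|\ll\Theta_n^{-1}+\sigma+\kappa\Bigl(\sum_j\sigma^{1-j}|k_j|\Bigr).
\end{equation}
Taking first $\sigma$ and then $k$ small shows that the maps $u^n$ are asymptotically equicontinuous in $Q$ on compact sets. They are asymptotically equicontinuous in $X$ because $f$ is a quasi-isometry. The Arzel\`a--Ascoli theorem therefore gives a continuous limit $U$, which satisfies (b). The map $U(Q,\cdot)-U(Q,0)$ is the $B'$-component of a blow-down of $f$ along $(p_n(Q,0),\Theta_n)$, so (a) follows from Theorem \ref{thm:pansu}.

Next we estimate the increments of $P^n$. Fix $Q$ and $X$, a unit vector $k\in F_j$, and $\rho>0$. Let $\tau>0$ be small enough that $\kappa(\tau\rho^{1-j})\le\rho$. Divide the path
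\[
t\mapsto p_n(Q+te^bk,X),\qquad0\le t\le\tau,
\]
into $N=\lceil\tau\ell_n/(\rho^j\Theta_n)\rceil$ equal steps. For large $n$, each step has length $O(\rho\Theta_n)$ by \eqref{eq:E} and \eqref{eq:translate}. By \eqref{eq:equi} with $\sigma=\rho$, the function $u$ varies by $O(\rho\Theta_n)$ over the whole path. We may thus apply Lemma \ref{lem:chain} to the image of this path with $R\ll\rho\Theta_n$. It shows that the element
\[
a^n=\Delta_n^{-1}P\bigl(f(p_n(Q,X))^{-1}f(p_n(Q+\tau e^bk,X))\bigr)
\]
satisfies
\begin{equation}\label{eq:increment}
|a^n_i|\ll\tau\rho^{i-j}+\|\omega_\infty\|\tau^2\rho^{2-2j}+o(1)\qquad(i=1,2,3).
\end{equation}

Write $a*a'=a+a'+\frac12\omega_\infty(a_1,a_1')$. Under conjugation by $\Delta_n$, the group law of $\exp\fa$ converges to $*$, and $e^{\ad\Theta_nv}$ converges to $e^v$. By hypothesis (i), any element $g$ of length $O(\Theta_n)$ satisfies $\Delta_n^{-1}P(g)=o(1)$, and this applies in particular to the factor $c$ in \eqref{eq:product}. As long as $P^n(Q,X)$ and $u^n(Q,X)$ are bounded, \eqref{eq:product} therefore gives
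\begin{equation}\label{eq:cocycle}
P^n(Q+\tau e^bk,X)=P^n(Q,X)*e^{u^n(Q,X)}a^n+o(1).
\end{equation}
For the same reason, a bounded change in $X$ changes $P^n$ by $o(1)$. Starting from $P^n(0,0)=0$ and applying \eqref{eq:increment} and \eqref{eq:cocycle} repeatedly with $\rho=1$ and $X=0$, we see that on each compact set the maps $P^n$ are bounded and uniformly Lipschitz up to an error $o(1)$. This gives the limit $\Phi$. Property (c) follows from Lemma \ref{lem:sublinear}.

Finally, if $\Phi$ is differentiable at $Q$ then
\[
\Phi(Q+\tau e^bk)=\Phi(Q)*\bigl(\tau T_Qe^bk+o(\tau)\bigr).
\]
Letting $n\to\infty$ and then $\tau\to0$ in \eqref{eq:increment} and \eqref{eq:cocycle}, we find that the $A_i$-component of $e^{-U(Q,X)}T_Qe^bk$ is $O(\rho^{i-j})$. The implied constant does not depend on $\rho$, and $\rho>0$ is arbitrary, so this component vanishes unless $i=j$. This proves (d).
\end{proof}

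\begin{proof}[Proof of Proposition \ref{prop:limit}]
Set $t(Q)=U(Q,0)$. By \eqref{eq:extremal}, it suffices to show that $t=0$ and $\omega_\infty=0$.

By Rademacher's theorem $\Phi$ is differentiable at almost every $Q$. At such a point, property (d) gives $T_Q=e^{U(Q,X)}Me^{-b}$ for a degree-preserving linear map $M$. Since $M$ is the degree-preserving part of $T_Q$, it does not depend on $X$. Write $M_j$ for its restriction to $F_j$. Comparing the parts of $T_Q$ that raise degree by one at $X$ and at $0$, we obtain
\begin{equation}\label{eq:intertwine}
\bigl(U(Q,X)-t(Q)\bigr)M_j=M_{j+1}b.
\end{equation}
The map $d\Phi_1$ agrees with $M_1$ on $F_1$ and vanishes on the other $F_j$. Hence $\Phi_1$ depends only on $Q_1$. By (c), and since $\dim F_1=\dim A_1$, the map $M_1$ is invertible. It now follows from \eqref{eq:faithful} and the case $j=1$ of \eqref{eq:intertwine} that
\begin{equation}\label{eq:U}
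U(Q,X)=t(Q)+D_Qb
\end{equation}
for some linear map $D_Q:B\to B'$. By continuity this holds for every $Q$, and $D_Q$ is surjective by (a).

We claim that $D_Q$ is independent of $Q$. Fix $k\in F$ and $\eps>0$, and let $X=b\in B$ with $|b|\ge1$. Apply (b) to the vector $e^{-b}k$, whose component of degree $j$ is $O_k(|b|^{j-1})$, with $\sigma=\eps|b|$. This gives
\[
|D_{Q+k}b-D_Qb|\ll\eps|b|+O_{k,\eps}(1).
\]
The claim follows on letting $|b|\to\infty$ and then $\eps\to0$. Write $D$ for the common value of the $D_Q$.

We claim next that $t$ depends only on $Q_1$. By \eqref{eq:U}, and by (b) with $\sigma\to0$, we have
\[
|t(Q+e^bY)-t(Q)|\ll\kappa(|Y|)\qquad(Y\in F_1),
\]
uniformly in $b\in B$. If $k\in F$ has $k_1=0$, then the vectors $Y_i$ in \eqref{eq:generation} tend to zero as $\sigma\to\infty$. Hence $t(Q+k)=t(Q)$, as claimed.

Equation \eqref{eq:intertwine} now reads $M_{j+1}b=(Db)M_j$. It shows that $M$ is determined by $M_1$, and that $M_2F_2=B'A_1$. Each term of
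\begin{equation}\label{eq:dPhi}
d\Phi=e^tM+\tfrac12\omega_\infty(\Phi_1,d\Phi_1)
\end{equation}
therefore depends only on $Q_1$. It follows that for each $k\in F_2$ the function $\Phi(\cdot+k)-\Phi$ is constant, and hence that the derivative
\[
d\Phi(k)=M_2k+tM_2k\in A_2\oplus A_3
\]
is independent of $Q$. Thus both $M_2$ and $tM_2$ are constant. Since $M_2F_2=B'A_1$, \eqref{eq:faithful} implies that $t$ is constant. As $t(0)=0$, we conclude that $t=0$.

Finally, \eqref{eq:dPhi} now shows that on almost every translate of $F_1$ we have $d\Phi_3=\frac12\omega_\infty(\Phi_1,d\Phi_1)$. Pullback by a Lipschitz map commutes with the distributional exterior derivative, so $\omega_\infty(M_1\cdot,M_1\cdot)=0$ almost everywhere. Since $M_1$ is invertible, $\omega_\infty=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cosets}}
We first show that $\Lambda(\ell)=o(\ell^\delta)$ provided either $\delta=1/2$ or $\omega=0$. Suppose not, so that there exist $c>0$ and $L_n\to\infty$ with $\Lambda(L_n)\ge cL_n^\delta$. Choose $\ell_n\in[1,L_n]$ at which $\Lambda(\ell)/\ell^{\delta/2}$ is at least half of its supremum over that interval, and set $\Theta_n=\Lambda(\ell_n)$. Then
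\[
\Theta_n\ge\tfrac12cL_n^{\delta/2}\ell_n^{\delta/2}\ge\tfrac12c\ell_n^\delta.
\]
In particular $\Theta_n\to\infty$, and hence $\ell_n\to\infty$.

Hypothesis (i) of Proposition \ref{prop:limit} holds by Lemma \ref{lem:sublinear}, and hypothesis (ii) holds because $\delta=1/2$ or $\omega=0$. Hypothesis (iii) holds with $\eta=\delta/2$: it is trivial for $\tau\le1/\ell_n$, it follows from the choice of $\ell_n$ for $1/\ell_n\le\tau\le1$, and it follows from subadditivity for $\tau\ge1$. The proposition then gives $\Theta_n=o(\Theta_n)$, a contradiction.

In particular $\Lambda(\ell)\ll1+\ell^{1/2}$. We may therefore apply Proposition \ref{prop:limit} with $\ell_n=n^2$, $\Theta_n=n$ and $\eta=1/2$ to obtain
\begin{equation}\label{eq:omega}
\omega=0.
\end{equation}
The first part of the proof now applies for every $\delta>0$.\qed

\section{The quotient map}
In this section we prove Proposition \ref{prop:affine}. We compare the average slopes of $P\circ f$ along two nearby cosets of $E(F)$. These are related by conjugation, and this determines the displacement of one image coset relative to the other.

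\begin{proof}[Proof of Proposition \ref{prop:affine}]
By Lemma \ref{lem:good} there exist $x_n\in G$ and $L_n\to\infty$ such that the blow-down of $f$ along $(x_n,L_n)$ is a graded isomorphism $D$. Set $r_n=L_n^{1/10s}$. We drop the index $n$, and translate so that $x_n=1$ and $f(1)=1$. After a bounded perturbation we may assume that $f$ is Borel.

For $g\in G$ with $|g|\le r$ and $Q\in F$ with $|Q|\le2L$, define
\[
\Psi^g(Q)=P\bigl(f(g)^{-1}f(E(Q)g)\bigr).
\]
Since $E(Q)g=gE(e^{-\beta(g)}Q)$, Proposition \ref{prop:cosets} and \eqref{eq:leak} with $\sigma=1$ give
\begin{equation}\label{eq:small}
|u(E(Q)g)-u(g)|\le L^{o(1)}.
\end{equation}
By \eqref{eq:omega} the algebra $\fa$ is abelian, so \eqref{eq:product} becomes
\begin{equation}\label{eq:additive}
P(hh')=P(h)+e^{\ad\beta'(h)}P(h')+O\bigl((1+|\beta'(h)|+|\beta'(h')|)^3\bigr).
\end{equation}
The points $f(E(Q))$ and $f(E(Q)g)$ are at distance $O(r)$. Two applications of \eqref{eq:additive} therefore give
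\begin{equation}\label{eq:compare}
\Psi^1(Q)=e^{\ad u(g)}\Psi^g(Q)+O(r^3).
\end{equation}
By Lemma \ref{lem:chain} and \eqref{eq:small} we have $|\Psi^1|\le L^{1+o(1)}$, and hence $|\Psi^g|\le r^2L^{1+o(1)}$.

Let $\varphi$ be a fixed smooth probability density supported in the unit ball of $F$, dilated linearly by the factor $L$. Define linear maps $S^g:F\to\fa$ by
\[
S^g(k)=-\int_F\Psi^g\,\partial_k\varphi,
\]
and write $S=S^1$, with components $S_i:F\to A_i$. By \eqref{eq:compare},
\begin{equation}\label{eq:slopes}
S^g=e^{-\ad u(g)}S+O(r^5/L).
\end{equation}

We need two estimates on these maps. For the first, let $Y\in K$ with $|Y|\le1$, and set $k=e^{\beta(g)}Y$, so that $|k|\ll r^{s-1}$. The points $E(Q)g$ and $E(Q+k)g$ are at bounded distance, so \eqref{eq:small} and \eqref{eq:additive} give $|\Psi^g(Q+k)-\Psi^g(Q)|\le L^{o(1)}$. By Taylor's theorem applied to $\varphi$, the integral of this difference against $\varphi$ is
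\[
S^g(k)+O\bigl(|k|^2L^{-2}\sup|\Psi^g|\bigr)=S^g(k)+o(1).
\]
Hence
\begin{equation}\label{eq:horizontal}
|S^g(e^{\beta(g)}Y)|\le L^{o(1)}.
\end{equation}

For the second, note that changing the components of $Q$ of degree at least $j$ moves $E(Q)$ a distance $O(L^{1/j})$. By \eqref{eq:small} and \eqref{eq:additive}, this changes $\Psi^1_1$ by $O(L^{1/2})$ when $j=2$, and changes $\Psi^1_2$ by $O(L^{2/3})$ when $j=3$. Moreover, $\Psi_1^1(Q)=DQ_1+o(L)$ by the choice of $x_n$ and $L_n$. It follows that
\begin{equation}\label{eq:triangular}
S_1|_K=D|_K+o(1),\qquad S_1|_{F_j}=O(L^{-1/2})\ \ (j\ge2),\qquad S_2|_{F_j}=O(L^{-1/3})\ \ (j\ge3).
\end{equation}

Now substitute \eqref{eq:slopes} into \eqref{eq:horizontal} and take the $A_2$-component. By \eqref{eq:triangular} and the choice of $r$, this gives
\[
\bigl|S_2(Y)+S_2(\beta(g)Y)-u(g)S_1(Y)\bigr|\le L^{o(1)}.
\]
The case $g=1$ shows that $|S_2(Y)|\le L^{o(1)}$. By \eqref{eq:faithful} and \eqref{eq:triangular}, the linear map $B'\to\Hom(K,A_2)$ given by $v\mapsto vS_1|_K$ has a left inverse of bounded norm. Applying this left inverse, we obtain a linear map $\theta:B\to B'$ such that
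\[
|u(g)-\theta\beta(g)|\le r^{o(1)}\qquad\text{whenever }|g|\le r.
\]

Finally, since $f$ is a quasi-isometry, the image under $u$ of the ball of radius $r$ is contained in a ball of radius $O(r)$ and is $O(1)$-dense in a ball of radius $\gg r$ about the origin. Since $\dim B=\dim B'$, it follows that for large $n$ the map $\theta$ is invertible with $\|\theta^{\pm1}\|\ll1$.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Proposition \ref{prop:average}]
We may assume that $\phi$ is Borel. Apply Lemma \ref{lem:good} to obtain $x_n$ and $r_n$ along which the blow-down of $\phi$ is a graded isomorphism $D$. Again we drop the index $n$, and translate so that $x_n=1$ and $\phi(1)=1$.

On the ball of radius $R/2$ we have $|\beta\phi-\chi|\le r^{o(1)}$. Define
\[
\tilde\phi(x)=\phi(x)\exp\bigl(\chi(x)-\beta\phi(x)\bigr).
\]
Then $\beta\tilde\phi=\chi$, and $\tilde\phi$ is within distance $r^{o(1)}$ of $\phi$.

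We first smooth $\tilde\phi$. Since $\fc$ is abelian, each fibre of $\beta$ is an affine space, and left translations act affinely between fibres. Fix a smooth probability density $\zeta$ supported in the unit ball of $G'$. Define $\hat\phi(x)$ to be the barycentre, in the fibre $\beta^{-1}(\chi(x))$, of the points $\tilde\phi(y)\exp\chi(y^{-1}x)$ with respect to the measure $\zeta(y^{-1}x)\,dy$. This construction commutes with left translations of $G'$ and $G$.

To estimate $\hat\phi$ near a point $x$, we may therefore assume that $x=1$ and $\tilde\phi(x)=1$. By \eqref{eq:guiv}, all the relevant values of $\tilde\phi$ then have exponential coordinates of size at most $r^{o(1)}$. Differentiating under the integral shows that, on the ball of radius $R/3$, the map $\hat\phi$ is smooth and lies within distance $r^{o(1)}$ of $\phi$. It also shows that the left-trivialised derivative $\alpha(x)\in\Hom(\g',\g)$ of $\hat\phi$ satisfies
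\[
\|\alpha(x)\|\le r^{o(1)}.
\]

Given a linear map $\alpha:\g'\to\g$, set
\[
\Omega(\alpha)(X,Y)=\alpha[X,Y]-[\alpha X,\alpha Y].
\]
Thus $\Omega$ is a polynomial map whose zeros are the Lie algebra homomorphisms. Viewing $X$ and $Y$ as left-invariant vector fields, the Maurer--Cartan equation for $\hat\phi$ reads
\begin{equation}\label{eq:MC}
\Omega(\alpha)(X,Y)=X(\alpha Y)-Y(\alpha X).
\end{equation}
Each $\alpha(x)$ lies in the affine space of linear maps whose $B$-component is $d\chi$. Since $\fc$ is abelian, $\Omega$ is an affine function on this space.

Let $\psi$ be the pushforward under $\delta_r$ of a fixed smooth, compactly supported probability density on $G'$. Its support has radius $O(r)=o(R)$. For each $X\in\g'$, the pullback of the vector field $rX$ under $\delta_r$ has polynomial coefficients that are bounded independently of $r\ge1$. Hence $\|X\psi\|_1\ll|X|/r$. Set $\bar\alpha=\int\alpha\psi$. Integrating \eqref{eq:MC} against $\psi$ by parts, we find that
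\[
\|\bar\alpha\|\le r^{o(1)},\qquad\|\Omega(\bar\alpha)\|\le r^{-1+o(1)}.
\]
Theorem \ref{thm:loj} therefore gives a Lie algebra homomorphism $\sigma:\g'\to\g$ with $\|\sigma-\bar\alpha\|=o(1)$.

It remains to show that $\sigma$ is an isomorphism. Write $\pi$ for the projections of the groups and their Lie algebras to their abelianisations. On the support of $\psi$ we have $\pi\hat\phi=D\pi+o(r)$, and so
\[
\pi\bar\alpha X=-\int\pi\hat\phi\cdot X\psi=D\pi X+o(1).
\]
For large $n$ the homomorphism $\sigma$ is therefore surjective on abelianisations, and hence surjective, since $\g$ is nilpotent. The two algebras have the same dimension by Theorem \ref{thm:pansu}, so $\sigma$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x_n$, $r_n$ and $\theta_n$ be given by Proposition \ref{prop:affine}, and let $\phi:G'\to G$ be a quasi-inverse of $f$. Then the hypothesis of Proposition \ref{prop:average} holds with $y_n=f(x_n)$, with $\chi_n=\theta_n^{-1}\beta'$, and with $R_n$ a small constant multiple of $r_n$.
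\end{proof}

\section{Applications}\label{sec:apps}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
A finitely generated group quasi-isometric to $\Gamma$ has polynomial growth. By \cite{gromov,losert}, any finitely generated group of polynomial growth maps with finite kernel onto a cocompact lattice in its Mal'cev--Losert completion. It is therefore quasi-isometric to the identity component $G'$ of that completion, which is simply connected, nilpotent and of finite index. By Theorem \ref{thm:main}, $G'$ is quasi-isometric to $G$ if and only if it is isomorphic to $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ball}]
Suppose that $(H_i,S_i)$ is a sequence of counterexamples with radii $n_i\to\infty$. After passing to a subsequence, these converge in the space of marked groups to some $(H,S)$, and the embeddings converge pointwise to a quasi-isometry $H\to\Gamma$. By Corollary \ref{cor:groups}, the identity component of the completion of $H$ is isomorphic to $G$.

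Since $H$ is virtually nilpotent it is finitely presented, say by its relations of length at most $r$. For large $i$ we have $r\le n_i$ and $\langle S_i\mid R_{H_i,S_i}(r)\rangle\cong H$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:matrices}]
The group is a lattice in the Lie group with Lie algebra $\g=\R^n\rtimes\U$, and $\gamma_j\g=\U^{j-1}\R^n$ for $j\ge2$. Condition \eqref{eq:nondeg} thus implies that $\fc=\R^n$ and that this Lie group is of affine type. By Theorem \ref{thm:main}, two such groups are quasi-isometric if and only if their Lie algebras are isomorphic.

An isomorphism of Lie algebras preserves $\fc$, and its restriction to $\fc$ conjugates one space $\U$ to the other. Conversely, conjugate spaces define isomorphic Lie algebras.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ideals}]
Since $I\subseteq\m^3$, the module $\R[x_1,\ldots,x_k]/I$ satisfies \eqref{eq:nondeg}. As in the previous proof, $G_I$ and $G_J$ are therefore quasi-isometric if and only if the two modules become isomorphic after a linear change of variables. A cyclic module is determined by its annihilator, so this proves the first assertion.

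For the second, take $k=2$, with variables $x$ and $y$. For $q$ in the $d$-dimensional span of $y^4,\ldots,y^{d+3}$, set
\[
I_q=(x^3+q)+\m^{d+4}.
\]
The lowest-degree terms of the elements of $I_q$ generate the ideal $(x^3)+\m^{d+4}$, whatever the choice of $q$. Hence the groups $G_{I_q}$ all have the same associated graded Lie algebra. The same fact shows that $q-q'\notin I_q$ when $q\ne q'$, so that $q\mapsto I_q$ is injective. Each quasi-isometry class is therefore the preimage of an orbit of $\GL_2(\R)$ under an injective semialgebraic map, and so has dimension at most $4$.
\end{proof}

\end{document}
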